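\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hgt}{ht}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\title[Affine vertex algebras and wall-crossing]{Quasi-lisse affine vertex algebras and wall-crossing invariants}
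\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B69, 17B67, 17B37, 13F60, 81R10}
\keywords{Affine vertex algebras, Deligne exceptional series, Schur index, BPS quivers, Quantum dilogarithm, Hall algebras, Macdonald identities}

\begin{document}

\begin{abstract}
We prove the C\'ordova--Shao conjecture for the Minahan--Nemeschansky theories of types $E_6$, $E_7$, $E_8$, for the rank one theory of type $D_4$, and for the Argyres--Douglas theories $D_p(\g)$ with $p$ prime to the Coxeter number. In each case the trace of the Kontsevich--Soibelman operator of the BPS quiver converges and gives the full character of a quasi-lisse simple affine vertex algebra. This covers the simply laced Deligne exceptional series at level $-h/6-1$, including its non-admissible members, and all boundary admissible levels in types $ADE$. The proof rests on an extension of the Macdonald identity from the Coxeter element to positive braids.
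\end{abstract}

\maketitle

\section{Introduction}

Every four-dimensional $N=2$ superconformal field theory has an associated vertex algebra, whose character is the Schur index of the theory \cite{BLL}. The basic examples are the rank one theories with flavor symmetry $\g=A_1$, $A_2$, $D_4$, $E_6$, $E_7$, $E_8$, the simply laced members of the Deligne exceptional series. They give the simple affine vertex algebras $V_k(\g)$ at level $k=-h/6-1$, where $h$ is the Coxeter number. These algebras are quasi-lisse \cite{AM}, and Arakawa and Kawasetsu \cite{AK} used this to write their characters as modular or quasimodular forms. The last four are not admissible. The last three come from the Minahan--Nemeschansky theories, for which no $N=2$ Lagrangian is known.

C\'ordova and Shao \cite{CS}, building on \cite{KS,CNV}, conjectured that the Schur index can also be computed from the massive BPS particles of the theory. The particles are encoded in a quiver, and the index should be the trace of an ordered product of quantum dilogarithms, the {\em Kontsevich--Soibelman operator}. The character of $V_{-6}(E_8)$, for instance, should be determined by a quiver with ten vertices. The study of this conjecture was proposed as a problem in \cite{AK}. Even the convergence of the trace is in question. Already for $D_4$ the multiple sum in \cite{CS} fails to converge absolutely, and it was suggested in \cite{CGS} that one should first collect the terms in each half of the operator. The evidence in \cite{CS,CSVY,CGS} for interacting theories consists mostly of comparisons of the first terms. Some of the resulting identities attached to $\mathfrak{sl}_2$ were proved in \cite{JM}.

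In this paper we prove the conjecture, with its convergence assertion and all flavor variables, for the six theories above. We also prove it for the Argyres--Douglas theories $D_p(\g)$ of \cite{CD1,CDG}, where $\g$ is simply laced and $p$ is prime to $h$. Their vertex algebras are the boundary admissible affine vertex algebras $V_{-h+h/p}(\g)$ \cite{SXY}. The precise statement is Theorem \ref{Th:main}. We make no claim about BPS quivers outside these families.

The proof attaches to a word $\bi$ in the simple roots of $\g$ a series $Z$, which counts cyclic chains of representations of the Dynkin quiver. For suitable words, reflection functors identify $Z$ with half of the Kontsevich--Soibelman operator, up to an explicit central factor. The exceptional theories come from words with only $\operatorname{rank}\g+2$ letters. We then express the trace through Lusztig's braid group action on the zero weight spaces of the quantum group (Theorem \ref{Th:trace}). For a Coxeter word this is the Macdonald identity in the form given by Kostant \cite{Kos}. For the exceptional words it becomes the character formula conjectured by Kac and Wakimoto \cite{KW2} and proved by Bezrukavnikov, Kac and Krylov \cite{BKK}, which we use as an input.

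Several ingredients have antecedents. Sums over dominant weights of the kind in Theorem \ref{Th:trace} were proposed for Schur indices in \cite{GRRY,BN,SXY}. The realization of simple reflections by mutations is taken from \cite{GS,IIO}, and maximal green sequences for our quivers were found in \cite{CD2,CDG,IIO}. The limit of tensor products in Section \ref{sec:trace} is Lusztig's \cite{Lus}. Lemma \ref{Lem:compact} is a non-archimedean relative of a compactness theorem of Voigt and Yuncken \cite{VY}.

\section{BPS quivers and the C\'ordova--Shao index}

Throughout, $\g$ is a simply laced simple Lie algebra of rank $\ell$, with simple roots $\alpha_i$ ($i\in I$), root system $\Delta$, root lattice $Q$, dominant weights $P_+$ and Weyl group $W$. Roots have square length $2$, and $\rho$ is the Weyl vector. We put
\[
q=v^2,\qquad (x;q)_\infty=\prod_{n\geq0}(1-xq^n),\qquad (q)_n=\prod_{j=1}^n(1-q^j).
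\]
We write $\ch V_k(\g)=\sum_{n,\nu}\dim V_k(\g)_{n,\nu}\,q^nz^\nu$, where $n$ is the conformal weight and $\nu\in Q$ is the $\g$-weight.

A {\em seed} is a lattice $\Gamma$ with an integral skew-symmetric form $\langle\ ,\ \rangle$ and a basis $B$. It is determined by its quiver, which has vertex set $B$ and $\max(\langle\gamma,\gamma'\rangle,0)$ arrows from $\gamma$ to $\gamma'$. Let $\Gamma_0$ be the kernel of the form, and let $C(B)=\sum_{\gamma\in B}\Z_{\geq0}\gamma$. We consider formal series $Y=\sum_{\gamma\in C(B)}Y_\gamma X_\gamma$ with $Y_\gamma\in\Q(v)$, multiplied by the rule
\[
X_\gamma X_{\gamma'}=v^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'}.
\]
The quantum dilogarithm is
\[
\Psi(\gamma)=(-vX_\gamma;q)_\infty^{-1}=\sum_{n\geq0}\frac{(-vX_\gamma)^n}{(q)_n}.
\]

The {\em mutation} of a basis at one of its elements $\beta$ replaces $\beta$ by $-\beta$, and every other element $\gamma$ by $\gamma+\max(\langle\gamma,\beta\rangle,0)\beta$. A sequence of mutations starting from $B$, at vectors $\beta_1,\dots,\beta_N$, is {\em green} if all $\beta_t$ lie in $C(B)$. Each element of a basis reached in this way lies in $C(B)$ or in $-C(B)$. This is the sign coherence theorem \cite{DWZ}. The sequence is {\em maximal} if the final basis lies in $-C(B)$. In that case the product
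\[
S=\Psi(\beta_1)\Psi(\beta_2)\cdots\Psi(\beta_N)
\]
does not depend on the sequence \cite{Kel}.

The Kontsevich--Soibelman operator is $S\bar S$, where $\bar S=\sum S_\gamma X_{-\gamma}$. Its trace is obtained by discarding the terms $X_\gamma$ with $\gamma\notin\Gamma_0$.

\begin{Def}[\cite{CS,CGS}]
The {\em C\'ordova--Shao index} of a quiver with a maximal green sequence is
\[
\mathcal I=(q)_\infty^{\operatorname{rank}\Gamma/\Gamma_0}\sum_{\gamma-\gamma'\in\Gamma_0}S_\gamma S_{\gamma'}X_{\gamma-\gamma'}.
\]
We say that it {\em converges} if $S_\gamma\to0$ in $\Q((v))$ as $\gamma\to\infty$.
\end{Def}

Split $I=I_1\sqcup I_2$ so that adjacent nodes lie in different parts. For $p\geq2$, the quiver $\cQ_p(\g)$ has vertices $\gamma_{i,n}$ ($i\in I$, $n\in\Z/p$) and arrows
\[
\gamma_{i,n}\to\gamma_{i,n+1}\quad(i\in I),\qquad
\gamma_{i,n+1}\to\gamma_{j,n}\to\gamma_{i,n}\quad(i\in I_1,\ j\in I_2\text{ adjacent}),
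\]
with opposite arrows cancelled. It is the BPS quiver of $D_p(\g)$ \cite{CDG}.

The quiver $\cQ(r,s)$ has vertices $\sa_1,\dots,\sa_r,\sbb_1,\dots,\sbb_s,\scc,\sd$ and arrows
\[
\scc\to\sa_n\to\sd\quad(1\leq n\leq r),\qquad \sd\to\sbb_n\to\scc\quad(1\leq n\leq s).
\]
The BPS quivers of the rank one theories of types $D_4$, $E_6$, $E_7$, $E_8$ are $\cQ(2,2)$, $\cQ(3,3)$, $\cQ(3,4)$, $\cQ(3,5)$ \cite{CD2}. Those of types $A_1$ and $A_2$ are $\cQ_3(A_1)$ and $\cQ_2(A_2)$.

\begin{Th}\label{Th:main}
Consider one of the following cases.
\begin{enumerate}
\item The quiver is $\cQ_p(\g)$ with $p\geq2$ prime to $h$, and $k=-h+h/p$.
\item The quiver is $\cQ(2,2)$, $\cQ(3,3)$, $\cQ(3,4)$ or $\cQ(3,5)$, the Lie algebra $\g$ is $D_4$, $E_6$, $E_7$ or $E_8$ respectively, and $k=-h/6-1$.
\end{enumerate}
Then the C\'ordova--Shao index converges. There is an isomorphism $\delta:Q\to\Gamma_0$ such that, with $X_{\delta(\nu)}=z^\nu$,
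\[
\mathcal I=\ch V_k(\g).
\]
\end{Th}

In case (1) we have $\delta(\alpha_i)=\sum_n\gamma_{i,n}$. In case (2) the simple roots go to $\sa_1+\sbb_1$, $\scc+\sd$, $\sa_{n+1}-\sa_n$ and $\sbb_{n+1}-\sbb_n$. The proof occupies the rest of the paper.

\section{Cyclic chains of quiver representations}\label{sec:chains}

Fix a word $\bi=(i_1,\dots,i_m)$ in which every element of $I$ occurs, and read its positions modulo $m$. Let $\Gamma$ be the lattice of maps $\gamma:\Z/m\to Q$ such that
\[
\gamma(a)-\gamma(a-1)=d_a(\gamma)\,\alpha_{i_a}
\]
for some integers $d_a(\gamma)$. Suppose that $a<a^+\leq a+m$ are consecutive positions of the letter $i$. The {\em $i$-interval} with left end $a$ and right end $a^+$ is the element of $\Gamma$ equal to $\alpha_i$ at $a,\dots,a^+-1$ and to $0$ elsewhere. Let $B_i$ be the set of $i$-intervals. Then $B_\bi=\bigsqcup_iB_i$ is a basis of $\Gamma$. We write $\delta(\nu)$ for the constant map with value $\nu\in Q$, and $z^\nu=X_{\delta(\nu)}$.

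Choose an orientation $\Omega$ of the Dynkin diagram, with Euler form $\chi_\Omega$. Put
\[
\chi(\gamma,\gamma')=\sum_ad_a(\gamma)\,\chi_\Omega(\alpha_{i_a},\gamma'(a)),\qquad
\langle\gamma,\gamma'\rangle=\chi(\gamma',\gamma)-\chi(\gamma,\gamma').
\]
Summation by parts gives
\begin{equation}\label{eq:form}
\langle\gamma,\gamma'\rangle=-\sum_ad_a(\gamma)\,y_a(\gamma'),\qquad
y_a(\gamma')=(\alpha_{i_a},\gamma'(a-1))+d_a(\gamma').
\end{equation}
Thus the form does not depend on $\Omega$, and $\delta(Q)\subset\Gamma_0$. The quiver of $B_\bi$ has an arrow from each $i$-interval to the next one if $|B_i|\geq3$. For adjacent $i$ and $j$, it has an arrow from an $i$-interval $\gamma$ to a $j$-interval $\gamma'$ when the left end of $\gamma$ lies in $\gamma'$ and the right end does not.

\begin{Lem}\label{Lem:kernel}
Suppose that $w=s_{i_m}\cdots s_{i_1}$ is elliptic, that is, fixes no nonzero vector. Then $\Gamma_0=\delta(Q)$.
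\end{Lem}
\begin{proof}
Let $\gamma\in\Gamma_0$. Pairing with the intervals shows that $y_a(\gamma)$ depends only on the letter $i_a$. So $y_a(\gamma)=(\alpha_{i_a},\mu)$ for some weight $\mu$. This means that $\gamma(a)-\mu=s_{i_a}(\gamma(a-1)-\mu)$. Hence $w$ fixes $\gamma(0)-\mu$, and $\gamma(a)=\mu$ for all $a$.
\end{proof}

A {\em chain} of dimension $\gamma$ over a finite field $\mathbb F$ consists of representations $M_a$ ($a\in\Z/m$) of the quiver $(I,\Omega)$ with dimension vectors $\gamma(a)$, together with morphisms $M_{a-1}\to M_a$ that are bijective at every vertex other than $i_a$. Let $N_\gamma$ be the number of isomorphism classes of such chains, each counted with weight $1/|\Aut|$. With $v=|\mathbb F|^{1/2}$, put
\[
Z=\sum_{\gamma\in C(B_\bi)}v^{\chi(\gamma,\gamma)}N_\gamma X_\gamma .
\]

Let $\ff=\bigoplus_\nu\ff_\nu$ be the $\Q(v)$-algebra with generators $\theta_i$ and the quantum Serre relations. Define operators $e_i$ on $\ff$ by $e_i(1)=0$ and
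\[
e_i(\theta_jx)=\delta_{ij}x+v^{-(\alpha_i,\alpha_j)}\theta_je_i(x).
\]
Then $\ff=\bigoplus_{l\geq0}\theta_i^{(l)}\ker e_i$ \cite{Kas1}. For $d\in\Z$ define $\Lambda_i^d:\ff_\nu\to\ff_{\nu+d\alpha_i}$ by
\begin{equation}\label{eq:Lambda}
\Lambda_i^d(\theta_i^{(l)}x)=\frac{(-1)^lv^{l'(l+1)}}{(q)_l}\,\theta_i^{(l')}x\qquad(x\in\ker e_i,\ l'=l+d),
\end{equation}
with value $0$ if $l'<0$.

\begin{Pro}\label{Pro:hall}
With $d_a=d_a(\gamma)$, we have
\[
Z_\gamma=\tr\bigl(\Lambda_{i_m}^{d_m}\cdots\Lambda_{i_1}^{d_1}\mid\ff_{\gamma(0)}\bigr).
\]
In particular $Z$ is a series over $\Q(v)$, independent of $\mathbb F$ and $\Omega$.
\end{Pro}
\begin{proof}
The Hall algebra of $(I,\Omega)$ has a basis $u_M$ and the product
\[
u_Mu_N=v^{\chi_\Omega(M,N)}\sum_LF^L_{MN}u_L,
\]
where $F^L_{MN}$ counts the subrepresentations of $L$ of type $N$ with quotient of type $M$. By \cite{Rin,Gre} it is the specialization of $\ff$, with $\theta_i^{(n)}=v^{n(n-1)}u_{S_i^n}$ for the simple representation $S_i$. Moreover, for the form $(u_M,u_N)=\delta_{MN}/|\Aut M|$, the adjoint of right multiplication by $\theta_i$ acts on $\ff_\nu$ as $v^{(\alpha_i,\nu)-2}e_i/(q-1)$.

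Define $R_i^d:\ff_\nu\to\ff_{\nu+d\alpha_i}$ by
\[
R_i^du_M=|\Aut M|^{-1}\sum_Nn(M,N)\,u_N,
\]
where $n(M,N)$ counts the morphisms $M\to N$ that are bijective away from $i$. Then $N_\gamma$ is the trace of $R_{i_m}^{d_m}\cdots R_{i_1}^{d_1}$ on $\ff_{\gamma(0)}$.

The number of such morphisms with kernel $S_i^t$, image $J$ and cokernel $S_i^s$, where $s=t+d$, is $F^M_{J,S_i^t}F^N_{S_i^s,J}|\Aut J|$. So, up to the twisting factors, the $t$-th term of $R_i^d$ is the adjoint of right multiplication by $u_{S_i^t}$ followed by left multiplication by $u_{S_i^s}$. Explicitly, with $\eta=\nu-t\alpha_i$, it is
\[
v^{-s\chi_\Omega(\alpha_i,\eta)-t\chi_\Omega(\eta,\alpha_i)-s(s-1)-t(t-1)}\cdot
\frac{v^{t(\alpha_i,\nu)-t(t+1)}}{(q-1)^t\,[t]!}\;\theta_i^{(s)}e_i^t .
\]
Therefore
\begin{equation}\label{eq:R}
v^{d\chi_\Omega(\alpha_i,\nu+d\alpha_i)}R_i^d=\sum_t\frac{(-1)^tv^{d-td-t(t-1)/2}}{(q)_t}\,\theta_i^{(t+d)}e_i^t .
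\end{equation}

For $x\in\ker e_i$ we have $e_i\theta_i^{(l)}x=v^{1-l}\theta_i^{(l-1)}x$. Hence \eqref{eq:R} sends $\theta_i^{(l)}x$ to $\theta_i^{(l')}x$ times a scalar that does not depend on $x$. To find the scalar, take $x=1$. Then
\[
R_i^du_{S_i^l}=\frac{q^{ll'}}{|GL_l(\mathbb F)|}\,u_{S_i^{l'}},\qquad |GL_l(\mathbb F)|=(-1)^lv^{l(l-1)}(q)_l,
\]
which gives the scalar in \eqref{eq:Lambda}. So \eqref{eq:R} equals $\Lambda_i^d$. The powers of $v$ on the left of \eqref{eq:R} multiply to $v^{\chi(\gamma,\gamma)}$ around the cycle.
\end{proof}

For $i\in I$ define an automorphism $\sigma_i$ of $\Gamma$ as follows. It sends an $i$-interval to minus the preceding $i$-interval. If $j$ is adjacent to $i$, it adds to a $j$-interval $\gamma$ all the $i$-intervals whose right end lies in $\gamma$. It fixes the other intervals. Note that $\sigma_i\delta(\nu)=\delta(s_i\nu)$. We let $\sigma_i$ act on series by $X_\gamma\mapsto X_{\sigma_i\gamma}$. Let $A_i$ be the part of $Z$ supported in $C(B_i)$.

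\begin{Pro}\label{Pro:reflect}
The map $\sigma_i$ preserves $\langle\ ,\ \rangle$, and $A_i^{-1}Z=\sigma_i(ZA_i^{-1})$.
\end{Pro}
\begin{proof}
Let $a_1,\dots,a_n$ be the positions of the letter $i$. Let $\chi_n$ be the Euler form of the cyclic quiver with $n$ vertices. The part of a chain away from the vertex $i$ defines a representation $N$ of this quiver, with
\[
N(t)=\bigoplus_{j\text{ adjacent to }i}M_{a_t,j}.
\]
We compare two orientations that agree away from $i$.

If $i$ is a sink, the rest of the chain is a representation $M$ of the cyclic quiver, with $M(t)=M_{a_t-1,i}$, and a morphism $\phi:N\to M$. If $i$ is a source, it is a representation $M'$, with $M'(t)=M_{a_t,i}$, and a morphism $\psi:M'\to N$. The terms of $\chi(\gamma_1,\gamma_2)$ that involve the vertex $i$ are, in the two cases,
\[
\chi_n(M_1,M_2)-\chi_n(N_1,M_2)\qquad\text{and}\qquad\chi_n(M_1',M_2')-\chi_n(M_1',N_2).
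\]
The map $\sigma_i$ replaces $\dim M'$ by $\dim M=\dim N-\dim M'$. Under this substitution both expressions equal $-\chi_n(M_1',M_2)$. This proves the first assertion.

Let $Z^{\rm sur}$ count the chains with $\phi$ surjective, and $Z^{\rm inj}$ those with $\psi$ injective. Taking $M=N/M'$ shows that $Z^{\rm sur}=\sigma_i(Z^{\rm inj})$.

In the sink case, a general chain is obtained from a chain with a surjection $N\to J$ by choosing an extension $0\to J\to M\to K\to0$. The weighted number of extensions is
\[
|{\rm Ext}^1(K,J)|/|{\rm Hom}(K,J)|=q^{-\chi_n(K,J)}=q^{-\chi(\gamma_K,\gamma')},
\]
where $\gamma_K\in C(B_i)$ and $\gamma'$ are the dimensions of the two pieces. Since
\[
v^{\chi(\gamma_K+\gamma',\gamma_K+\gamma')}q^{-\chi(\gamma_K,\gamma')}X_{\gamma_K+\gamma'}
=v^{\chi(\gamma_K,\gamma_K)}X_{\gamma_K}\cdot v^{\chi(\gamma',\gamma')}X_{\gamma'},
\]
we get $Z=A_iZ^{\rm sur}$. In the source case the same argument, applied to the subobject $\ker\psi$, gives $Z=Z^{\rm inj}A_i$. By Proposition \ref{Pro:hall}, the two orientations give the same series $Z$.
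\end{proof}

Let $\gamma_1,\dots,\gamma_n$ be the $i$-intervals in cyclic order, and let $u_t=\gamma_t+\dots+\gamma_n$. Put
\begin{equation}\label{eq:P}
P_i=\Psi(u_n)\Psi(u_{n-1})\cdots\Psi(u_2)\,\Psi(\gamma_1)\Psi(\gamma_2)\cdots\Psi(\gamma_{n-1}).
\end{equation}
In particular $P_i=1$ if $n=1$.

\begin{Lem}\label{Lem:row}
We have $A_i=(qz^{\alpha_i};q)_\infty P_i$.
\end{Lem}
\begin{proof}
The series $A_i=A(\gamma_1,\dots,\gamma_n)$ counts all representations $M$ of the cyclic quiver. For $n=1$, Euler's identity gives
\[
A_i=\sum_l\frac{(-1)^lv^{l(l+1)}z^{l\alpha_i}}{(q)_l}=(qz^{\alpha_i};q)_\infty.
\]
Let $n\geq2$. The cokernel of the map $M(n-1)\to M(n)$ is a quotient of $M$, and its kernel is a subrepresentation. On the remaining subquotient this map is bijective. Counting extensions as above gives
\[
A(\gamma_1,\dots,\gamma_n)=\Psi(\gamma_n)\,A(\gamma_1,\dots,\gamma_{n-2},\gamma_{n-1}+\gamma_n)\,\Psi(\gamma_{n-1}).
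\]
The lemma follows by induction, because $z^{\alpha_i}$ is central.
\end{proof}

Now define
\[
G=Z\prod_{\alpha\in\Delta_+}(qz^\alpha;q)_\infty^{-1}.
\]
The reflection $s_i$ permutes the positive roots other than $\alpha_i$. So Proposition \ref{Pro:reflect} and Lemma \ref{Lem:row} give
\begin{equation}\label{eq:G}
P_i^{-1}G=\sigma_i(GP_i^{-1})\qquad(i\in I).
\end{equation}
In particular, $G$ is invariant under $\sigma_i$ if the letter $i$ occurs only once.

\section{Identification with the wall-crossing operator}

In case (1) of Theorem \ref{Th:main}, let $\mathbf c$ be a word that lists $I_1$ and then $I_2$. We take $\bi=\mathbf c^p$ and $B=B_\bi$. The quiver of $B$ is $\cQ_p(\g)$.

In case (2) the Dynkin diagram has a branch node $o$ and three arms, which we label outwards as $(j)$, $(x_1,\dots,x_{r-1})$ and $(y_1,\dots,y_{s-1})$. We take
\begin{equation}\label{eq:word}
\bi=(o,j,x_1,\dots,x_{r-1},o,j,y_1,\dots,y_{s-1}).
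\end{equation}
Let $\sa_1,\sbb_1$ be the $o$-intervals and $\scc,\sd$ the $j$-intervals, each pair in the order of its left ends. Put
\[
\sa_{n+1}=\sa_n+\delta(\alpha_{x_n}),\qquad\sbb_{n+1}=\sbb_n+\delta(\alpha_{y_n}).
\]
These vectors form a basis $B$ of $\Gamma$, whose quiver is $\cQ(r,s)$. The maps $\sigma_{x_n}$ and $\sigma_{y_n}$ permute $B$, by the transpositions $(\sa_n\ \sa_{n+1})$ and $(\sbb_n\ \sbb_{n+1})$. The other two act by
\begin{align*}
\sigma_o&:\ \sa_1\mapsto-\sbb_1,\quad\sbb_1\mapsto-\sa_1,\quad\scc\mapsto\scc+\sa_1,\quad\sd\mapsto\sd+\sbb_1,\\
\sigma_j&:\ \scc\mapsto-\sd,\quad\sd\mapsto-\scc,\quad\sa_n\mapsto\sa_n+\sd,\quad\sbb_n\mapsto\sbb_n+\scc,
\end{align*}
and $\sigma_o$ fixes $\sa_n$ and $\sbb_n$ for $n\geq2$.

In both cases $G$ is supported in $C=C(B)$. This needs an argument only in case (2). The coordinates of $\sa_r,\sbb_s,\scc,\sd$ in the basis $B$ are also coordinates in the basis $B_\bi$, so they are nonnegative on the support of $G$. By \eqref{eq:G}, the support is invariant under permutations of the $\sa_n$ and of the $\sbb_n$. So all the coordinates are nonnegative.

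The aim of this section is the following.

\begin{Th}\label{Th:SG}
In both cases $B$ has a maximal green sequence, and $S=G$.
\end{Th}

\begin{Lem}\label{Lem:mutate}
The successive mutations at the vectors in \eqref{eq:P} are defined, and they transform the set $B$ into $\sigma_i(B)$.
\end{Lem}
\begin{proof}
For $n=1$ we have $\sigma_i(B)=B$. Let $n\geq2$.

The mutation at $u_t$ turns $\gamma_{t-1}$ into $u_{t-1}$ if $t\geq3$, and turns $-u_{t+1}$ into $\gamma_t$ if $t<n$. So after the first $n-1$ steps $B_i$ has become $\{\gamma_1,\dots,\gamma_{n-1},-u_2\}$. For $t\geq2$, the mutation at $\gamma_t$ then turns $-u_t$ into $-u_{t+1}$. At the end we have $-B_i=\sigma_i(B_i)$.

Any other $\gamma\in B$ is of one of two kinds. Either it is orthogonal to $B_i$ and fixed by $\sigma_i$, in which case no mutation changes it. Or there is $t\in\Z/n$ such that
\[
\langle\gamma,\gamma_t\rangle=1,\qquad\langle\gamma,\gamma_{t+1}\rangle=-1,\qquad\sigma_i\gamma=\gamma+\gamma_t,
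\]
and $\gamma$ is orthogonal to the rest of $B_i$. Then the mutation at $\gamma_t$ replaces $\gamma$ by $\gamma+\gamma_t$, and the pairings that occur at the other steps are $0$ or $-1$.
\end{proof}

For a sequence $j_1,\dots,j_N$ in $I$, put $\varphi_t=\sigma_{j_1}\cdots\sigma_{j_t}$. We call the sequence {\em good} if $\varphi_N(B)\subset-C$, and $\varphi_{t-1}(B_{j_t})\subset C$ whenever $|B_{j_t}|\geq2$. Each $\varphi_t$ is an isometry. So by Lemma \ref{Lem:mutate} a good sequence gives a maximal green sequence, and
\begin{equation}\label{eq:S}
S=P_{j_1}\cdot\varphi_1(P_{j_2})\cdots\varphi_{N-1}(P_{j_N}).
\end{equation}
Let $\hgt:\Gamma\to\Z$ be the linear form equal to $1$ on $B$.

\begin{Lem}\label{Lem:good}
A good sequence exists.
\end{Lem}
\begin{proof}
By induction on $t$ and sign coherence, it is enough to check the signs of the heights.

In case (1), let $\pi:\Gamma\to Q$ send every $i$-interval to $\alpha_i$. Adjacent letters alternate in $\mathbf c^p$, so $\pi\sigma_i=s_i\pi$. Hence any reduced word for the longest element of $W$ is good.

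In case (2), let $\zeta$ be the cyclic permutation $\sa_n\mapsto\sa_{n+1}$, $\sbb_n\mapsto\sbb_{n+1}$, written as a product of the $\sigma_{x_n}$ and $\sigma_{y_n}$. We repeat the round $\sigma_o\,\zeta\,\sigma_j$ exactly $h/2$ times. Suppose that the heights of the images of $\sa_n,\sbb_n,\scc,\sd$ before a round are $(a_1,\dots,a_r;b_1,\dots,b_s;c,d)$. Put $c'=c+a_1$ and $d'=d+b_1$. The four vectors mutated in this round have heights $(a_1,b_1,c',d')$, and the heights after the round are
\[
(a_2+d',\dots,a_r+d',\,d'-b_1;\ \ b_2+c',\dots,b_s+c',\,c'-a_1;\ \ -d',\,-c').
\]
Starting with all heights equal to $1$, we obtain the following quadruples $(a_1,b_1,c',d')$.
\[
\begin{array}{ll}
D_4:&(1,1,2,2),\ (3,3,1,1),\ (2,2,1,1).\\[3pt]
E_6:&(1,1,2,2),\ (3,3,1,1),\ (4,4,3,3),\ (5,5,2,2),\ (3,3,1,1),\ (2,2,1,1).\\[3pt]
E_7:&(1,1,2,2),\ (3,3,1,1),\ (4,4,3,3),\ (5,7,2,4),\ (5,7,1,5),\\
&(8,4,3,3),\ (5,5,2,2),\ (3,3,1,1),\ (2,2,1,1).\\[3pt]
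E_8:&(1,1,2,2),\ (3,3,1,1),\ (4,4,3,3),\ (5,7,2,4),\ (5,9,1,7),\\
&(10,8,3,7),\ (11,7,4,4),\ (9,9,5,5),\ (8,10,3,5),\ (7,11,2,8),\\
&(9,7,1,5),\ (8,4,3,3),\ (5,5,2,2),\ (3,3,1,1),\ (2,2,1,1).
\end{array}
\]
All entries are positive, and after the last round all heights equal $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:SG}]
Take a good sequence, and put $C_t=\varphi_t(C)$. All series in this proof have constant term $1$. A series supported in a submonoid $D$ of $C_t$ factors uniquely as $Y_+Y_-$, with $Y_+-1$ supported in $\{\hgt>0\}$ and $Y_-$ supported in $\{\hgt\leq0\}$, within the algebra of series supported in $D$. This is seen by solving for the coefficients degree by degree.

We construct factorizations $\varphi_t(G)=R_tU_t$, with $R_t$ supported in $C_t\cap C$ and $U_t$ supported in $C_t\cap(-C)$. Start with $R_0=G$ and $U_0=1$. Given the factorization for $t-1$, put $P=P_{j_t}$ and $R_t=\varphi_{t-1}(P)^{-1}R_{t-1}$. This series is supported in $C_{t-1}\cap C$. By \eqref{eq:G},
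\[
R_tU_{t-1}=\varphi_{t-1}(P^{-1}G)=\varphi_t(GP^{-1}).
\]
So the product $R_tU_{t-1}$ is supported in $D=C_{t-1}\cap C_t$. Comparing its factorizations over $D$ and over $C_{t-1}$, we see that $R_t$ and $U_{t-1}$ are both supported in $D$. Put $U_t=U_{t-1}\varphi_t(P)$. Since $\varphi_t(B_{j_t})=-\varphi_{t-1}(B_{j_t})$, this series is supported in $C_t\cap(-C)$, and $\varphi_t(G)=R_tU_t$.

Finally $C_N\cap C=\{0\}$, so $R_N=1$. Hence $G=R_0$ equals the right side of \eqref{eq:S}.
\end{proof}

\section{A Macdonald identity for positive braids}\label{sec:trace}

In this section $\bi$ is again any word containing every element of $I$. Let $U$ be the quantized enveloping algebra of $\g$ over $\mathbb K=\mathbb R((v))$, with coproduct
\[
E_i\mapsto E_i\otimes1+K_i^{-1}\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i+1\otimes F_i.
\]
Let $L(\kappa)$ be its simple module of highest weight $\kappa\in P_+$, with weight spaces $L(\kappa)[\nu]$. Lusztig's operators $T_i$ act on finite-dimensional modules by
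\begin{equation}\label{eq:T}
T_iF_i^{(l)}\eta=(-1)^lv^{l(N-l+1)}F_i^{(N-l)}\eta\qquad(E_i\eta=0,\ K_i\eta=v^N\eta).
\end{equation}
They are the operators $T'_{i,-1}$ of \cite{Lus}, with $v$ replaced by $v^{-1}$. They satisfy the braid relations, and on a tensor product we have \cite[\S5.3]{Lus}
\begin{equation}\label{eq:Ttensor}
T_i=\Bigl(\sum_{n\geq0}(-v)^{-n}(q)_n\,F_i^{(n)}\otimes E_i^{(n)}\Bigr)(T_i\otimes T_i).
\end{equation}
On a zero weight space, $T_i$ acts by $(-1)^sv^{s(s+1)}$ on the part of spin $s$ for the $i$-th copy of $U_v(\mathfrak{sl}_2)$. The full twist acts by a scalar (see for example \cite{KT}):
\begin{equation}\label{eq:twist}
T_{w_0}^2=v^{(\kappa,\kappa+2\rho)}\quad\text{on }L(\kappa)[0].
\end{equation}
Put $T_\bi=T_{i_m}\cdots T_{i_1}$ and $\tau_\kappa(\bi)=\tr(T_\bi\mid L(\kappa)[0])$.

\begin{Th}\label{Th:trace}
We have $Z_\gamma\to0$ as $\gamma\to\infty$, and $\tau_\kappa(\bi)\to0$ as $\kappa\to\infty$. For every $\nu\in Q$,
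\[
(q)_\infty^m\sum_\gamma Z_\gamma Z_{\gamma+\delta(\nu)}=\sum_{\kappa\in P_+\cap Q}\tau_\kappa(\bi)\dim L(\kappa)[\nu].
\]
\end{Th}

Give $\mathbb K$ its $v$-adic absolute value. The absolute value of a sum of squares is the largest absolute value of its terms.

Each $L(\lam)$ carries the symmetric form for which the highest weight vector has square $1$ and $F_i$ is adjoint to $v^{-1}K_iE_i$. The product form on a tensor product has the same adjointness property. The crystal basis is orthonormal modulo $v$ \cite{Kas1}. So there are orthonormal bases, and $\|y\|=|(y,y)|^{1/2}$ is the maximum norm in any of them. Orthogonal projections have norm at most $1$, and
\[
\|A^*\|=\|A\|,\qquad\|A^*A\|=\|A\|^2,\qquad|\tr A|\leq\|A\|.
\]
On zero weight spaces $T_i$ is self-adjoint and has norm at most $1$.

Let $\Pi_i^n$ be the orthogonal projection onto the image of $F_i^n$. On a zero weight space it is the projection onto the part of spin at least $n$.

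\begin{Lem}\label{Lem:crystal}
For every $n$ there is a constant $R$ with the following property. If $\lam\in P_+$, the height of $\beta$ exceeds $R$, and $y\in L(\lam)[\lam-\beta]$, then $\|y\|=\max_i\|\Pi_i^ny\|$.
\end{Lem}
\begin{proof}
Modulo $v$, the operator $\Pi_i^n$ is the projection onto the span of the crystal basis elements $b$ with $\varepsilon_i(b)\geq n$. The crystal $B(\lam)$ embeds in $B(\infty)$, preserving the functions $\varepsilon_i$. Only finitely many $b\in B(\infty)$ satisfy $\varepsilon_i(b)<n$ for all $i$, because the $*$-involution identifies them with $B((n-1)\rho)$ \cite{Kas2}.
\end{proof}

\begin{Lem}\label{Lem:compact}
The norm of $T_\bi$ on $L(\kappa)[0]$ tends to $0$ as $\kappa\to\infty$.
\end{Lem}
\begin{proof}
All operators in this proof act on zero weight spaces. We first show that
\begin{equation}\label{eq:rank2}
\|T_jT_i\Pi_j^n\|\leq|v|^n\qquad(i\neq j).
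\end{equation}
If $i$ and $j$ are not adjacent, this holds because $T_i$ commutes with $T_j$ and $\Pi_j^n$. Otherwise we may restrict to a simple $U_v(\mathfrak{sl}_3)$-module, with highest weight $(a,b)$. Every spin $s$ in it satisfies $2s\leq a+b$, so we may assume $a+b\geq2n$. By the braid relation,
\[
(T_jT_i)^*(T_jT_i)=T_iT_j^2T_i=(T_iT_jT_i)^2\,T_j^{-2}.
\]
By \eqref{eq:twist}, the eigenvalues of this self-adjoint operator are powers of $v$ with exponents
\[
\tfrac23(a^2+ab+b^2)+2(a+b)-2s(s+1)\geq a+b.
\]
This proves \eqref{eq:rank2}.

Next we claim that, for any word containing $j$, we have $\|T_\bi\Pi_j^n\|\to0$ as $n\to\infty$, uniformly in the module. We use induction on the first position of $j$. The claim is clear if $i_1=j$. Otherwise write $T_\bi=T'T_i$ with $i=i_1$. For every $l$ we have $\|(1-\Pi_j^l)T_j^{-1}\|\leq|v|^{-l^2}$. So \eqref{eq:rank2} gives
\[
\|T'T_i\Pi_j^n\|\leq\max\bigl(\|T'\Pi_j^l\|,\ |v|^{n-l^2}\bigr).
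\]
The claim follows by taking first $l$ and then $n$ large.

Finally, fix $n$. For large $\kappa$, Lemma \ref{Lem:crystal} with $\lam=\beta=\kappa$ gives
\[
\|T_\bi\|=\|T_\bi^*\|\leq\max_j\|\Pi_j^nT_\bi^*\|=\max_j\|T_\bi\Pi_j^n\|.\qedhere
\]
\end{proof}

Fix $\nu\in Q$. Let ${}^\omega L(\lam)$ be the simple module with lowest weight $-\lam$. Let $M_\lam$ be the zero weight space of ${}^\omega L(\lam)\otimes L(\lam+\nu)$. It is the orthogonal sum of the spaces
\[
M_\lam^\beta={}^\omega L(\lam)[-\lam+\beta]\otimes L(\lam+\nu)[\lam-\beta].
\]
Let $\pi_\beta$ be the projection onto $M_\lam^\beta$, and let $T_i^d:M_\lam^\beta\to M_\lam^{\beta+d\alpha_i}$ be the components of $T_i$.

We write $\lam\to\infty$ when all $(\lam,\alpha_i)$ tend to infinity. Let $\theta_i$ act as $E_i$ on the lowest weight vector of the first factor, and as $F_i$ on the highest weight vector of the second. For fixed $\beta$ and large $\lam$, this identifies $M_\lam^\beta$ with $\ff_\beta\otimes\ff_{\beta+\nu}$, with scalars extended to $\mathbb K$.

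\begin{Lem}\label{Lem:limit}
On $M_\lam$ we have $\|T_i^d\|\leq|v|^{|d|}$ and $\|(1\otimes\Pi_i^n)T_i\|\leq|v|^n$. For each fixed $\beta$,
\[
\lim_{\lam\to\infty}T_i^d=(q)_\infty(-v)^{-d}\,\Lambda_i^d\otimes\Lambda_i^d.
\]
\end{Lem}
\begin{proof}
The space $M_\lam$ has an orthonormal basis of vectors $E_i^{(l)}x\otimes F_i^{(k)}y$, where
\[
F_ix=0,\quad K_ix=v^{-N}x,\quad E_iy=0,\quad K_iy=v^{N'}y,\quad N-2l=N'-2k.
\]
By \eqref{eq:T}, the operator $T_i\otimes T_i$ sends such a vector to
\[
(-1)^{N-l+k}v^{(N-l)(l+1)+k(N'-k+1)}\,E_i^{(N-l)}x\otimes F_i^{(N'-k)}y.
\]
Put $l'=l+d$ and $k'=k+d$. Only the term $n=N-l-l'$ of \eqref{eq:Ttensor} contributes to $T_i^d$. The operators $F_i^{(n)}$ and $E_i^{(n)}$ produce the quantum binomial coefficients
\[
v^{-nl}\frac{(q)_{n+l}}{(q)_n(q)_l}\qquad\text{and}\qquad v^{-nk}\frac{(q)_{n+k}}{(q)_n(q)_k}.
\]
Hence
\begin{equation}\label{eq:matrix}
T_i^d\bigl(E_i^{(l)}x\otimes F_i^{(k)}y\bigr)=(-1)^{l'+k}v^{ll'+kk'+l'+k}\,
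\frac{(q)_{n+l}(q)_{n+k}}{(q)_n(q)_l(q)_k}\,E_i^{(l')}x\otimes F_i^{(k')}y,
\end{equation}
and the result is $0$ if $l'$, $k'$ or $n$ is negative. Since $l'+k=l+k'\geq\max(|d|,k')$, the two estimates follow.

As $\lam\to\infty$, the operator $v^{-1}K_iE_i$ on each weight space of $L(\lam+\nu)$ at fixed depth converges to $e_i/(1-q)$ on $\ff$. This follows from the commutation relation between $E_i$ and $F_i$. So the decomposition $\bigoplus_kF_i^{(k)}\ker E_i$ converges to $\bigoplus_k\theta_i^{(k)}\ker e_i$. The same holds for the first factor, with $E_i$ and $F_i$ exchanged. Also $n\to\infty$ in \eqref{eq:matrix}. Comparison with \eqref{eq:Lambda} gives the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:trace}]
By Lemma \ref{Lem:compact}, $\tau_\kappa(\bi)\to0$. The multiplicity of $L(\kappa)$ in ${}^\omega L(\lam)\otimes L(\lam+\nu)$ equals $\dim L(\kappa)[\nu]$ for large $\lam$ \cite{PRV}. Therefore $\tr(T_\bi\mid M_\lam)$ converges to the right side of the formula.

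On the other hand, $\tr(T_\bi\mid M_\lam)=\sum_\beta t_\lam^\beta$, where
\[
t_\lam^\beta=\tr(\pi_\beta T_\bi\pi_\beta)=\sum_{\gamma(0)=\beta}\tr\bigl(T_{i_m}^{d_m(\gamma)}\cdots T_{i_1}^{d_1(\gamma)}\mid M_\lam^\beta\bigr).
\]
The term of index $\gamma$ has absolute value at most $|v|^{\sum_a|d_a(\gamma)|}$, and $\sum_ad_a(\gamma)=0$. So Lemma \ref{Lem:limit} and Proposition \ref{Pro:hall} give
\begin{equation}\label{eq:beta}
\lim_{\lam\to\infty}t_\lam^\beta=(q)_\infty^m\sum_{\gamma(0)=\beta}Z_\gamma Z_{\gamma+\delta(\nu)},
\end{equation}
and the series on the right converges.

We show that $t_\lam^\beta\to0$ as $\beta\to\infty$, uniformly in $\lam$. Let $\epsilon>0$. By Lemma \ref{Lem:compact}, the norm of $T_\bi$ on $L(\kappa)[0]$ is at most $\epsilon$ for all $\kappa$ outside a finite set. Let $\Pi$ be the orthogonal projection of $M_\lam$ onto the isotypic components indexed by this finite set. On the image of $\Pi$, the operators $T_i^{-1}$ have norm at most some constant $c$ independent of $\lam$. By Lemma \ref{Lem:limit},
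\[
\|(1\otimes\Pi_i^n)\Pi\|\leq c|v|^n\qquad(i\in I).
\]
Choose $n$ with $c|v|^n\leq\epsilon$. Lemma \ref{Lem:crystal}, applied to the second tensor factor, gives $\|\pi_\beta\Pi\|\leq\epsilon$ for all $\beta$ of sufficiently large height. For such $\beta$ we get $\|\pi_\beta T_\bi\|\leq\epsilon$, and so $|t_\lam^\beta|\leq\epsilon$.

It follows that the expressions \eqref{eq:beta} tend to $0$ as $\beta\to\infty$, and that their sum is $\lim_\lam\tr(T_\bi\mid M_\lam)$. For $\nu=0$ they are $(q)_\infty^m$ times sums of squares, so $Z_\gamma\to0$. The double sum over $\beta$ and $\gamma$ may therefore be written as a single sum over $\gamma$.
\end{proof}

Put
\[
D(q)=(q)_\infty^\ell\prod_{\alpha\in\Delta}(qz^\alpha;q)_\infty.
\]
The coefficients of the central series $(qz^\alpha;q)_\infty^{-1}$ tend to $0$. So Theorem \ref{Th:trace} and Lemma \ref{Lem:kernel} have the following consequence.

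\begin{Cor}\label{Cor:trace}
We have $G_\gamma\to0$ as $\gamma\to\infty$. If $w=s_{i_m}\cdots s_{i_1}$ is elliptic, then $\Gamma/\Gamma_0$ has rank $m-\ell$, and
\[
(q)_\infty^{m-\ell}\sum_{\gamma-\gamma'\in\Gamma_0}G_\gamma G_{\gamma'}X_{\gamma-\gamma'}
=\frac1{D(q)}\sum_{\kappa\in P_+\cap Q}\tau_\kappa(\bi)\ch L(\kappa).
\]
\end{Cor}

\section{Boundary admissible levels and the Deligne exceptional series}

We now complete the proof of Theorem \ref{Th:main}. By Theorem \ref{Th:SG} and Corollary \ref{Cor:trace}, it remains to check that $w$ is elliptic and to evaluate the sum over $\kappa$. Let $\phi_\kappa$ be the character of $W$ on the zero weight space of the simple $\g$-module of highest weight $\kappa\in P_+\cap Q$.

\begin{Lem}\label{Lem:periodic}
If $T_\bi^b=T_{w_0}^{2u}$, then $\tau_\kappa(\bi)=\phi_\kappa(w)\,q^{u(\kappa,\kappa+2\rho)/2b}$.
\end{Lem}
\begin{proof}
By \eqref{eq:twist}, the eigenvalues of $T_\bi$ on $L(\kappa)[0]$ are roots of unity times the stated power of $q$. The operators $T_i$ preserve the integral form of $L(\kappa)[0]$ and specialize to the reflections $s_i$ at $v=1$. This determines the constant.
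\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main} (1)]
First apply Corollary \ref{Cor:trace} to the Coxeter word $\mathbf c$ itself. Here $\Gamma=\delta(Q)$, and $G$ is $W$-invariant by \eqref{eq:G}. Since $G$ is supported in the positive cone, $G=1$. We obtain the Macdonald identity
\begin{equation}\label{eq:Mac}
\sum_\kappa\tau_\kappa(\mathbf c)\ch L(\kappa)=D(q).
\end{equation}

Let $c\in W$ be the corresponding Coxeter element. As $p$ is prime to its order $h$, the element $c^p$ is elliptic. Also $\phi_\kappa(c^p)=\phi_\kappa(c)$, since $\phi_\kappa$ takes rational values. We have $T_{\mathbf c}^h=T_{w_0}^2$. So by Lemma \ref{Lem:periodic}, $\tau_\kappa(\mathbf c^p)$ is obtained from $\tau_\kappa(\mathbf c)$ by substituting $q^p$ for $q$. Hence \eqref{eq:Mac} gives
\[
\mathcal I=D(q^p)/D(q).
\]
This is the character of $V_{-h+h/p}(\g)$ \cite{KW1}.
\end{proof}

In case (2), put $b=k+h$. Thus $b=4,9,14,24$ for $\g=D_4,E_6,E_7,E_8$. Exactly one exponent of $\g$ is at least $b$, and $2b>h$. So there is exactly one positive root $\alpha_*$ whose height is divisible by $b$, and its height is $b$. We use the character formula of \cite{KW2,BKK}:
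\begin{equation}\label{eq:KW}
D(q)\,\ch V_k(\g)\sum_{y\in W}\varepsilon(y)z^{y\rho}
=\frac12\sum_{y\in W}\varepsilon(y)\sum_{\beta\in Q}\bigl(1+(\beta,\alpha_*)\bigr)\,q^{(\rho,\beta)+b(\beta,\beta)/2}\,z^{y(\rho+b\beta)}.
\end{equation}

\begin{Lem}\label{Lem:regular}
For the word \eqref{eq:word}, the element $w$ is elliptic and $T_\bi^b=T_{w_0}^2$. Moreover, $\phi_\kappa(w)$ is the value of $\ch L(\kappa)$ at $\exp(2\pi\sqrt{-1}\,\rho/b)$.
\end{Lem}
\begin{proof}
We have
\[
w^{-1}=s_o\,s_{x_1}\cdots s_{x_{r-1}}\,s_{\alpha_o+\alpha_j}\,s_{y_1}\cdots s_{y_{s-1}}.
\]
This is a product of reflections in an ordered basis of $Q$. Its characteristic polynomial is therefore $\det(tA+A^{T})$, where $A$ is upper unitriangular and $A+A^T$ is the Gram matrix of that basis. Put $\{n\}=1+t+\dots+t^{n-1}$. Expanding along the two arms gives
\[
\{r\}\{s\}\bigl((t-1)^2-t^{-1}\bigr)+\bigl(\{r\}+\{s\}\bigr)(2t-1+t^{-1})+2-t-t^{-1}.
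\]
In the four cases this equals
\[
(t^2+1)^2,\qquad t^6+t^3+1,\qquad t^7+1,\qquad t^8-t^4+1.
\]
So $w$ is elliptic. An elliptic class is determined by its characteristic polynomial \cite[\S3.2]{GP}, so $w$ is regular of order $b$ in the sense of Springer \cite{Spr}.

Each orbit of $w$ on $\Delta$ has $b$ elements and sum zero, so it contains an inversion of $w$. Thus every conjugate of $w$ has length at least $|\Delta|/b$. Since $|\Delta|/b=\ell+2=m$, the word \eqref{eq:word} is reduced and $w$ has minimal length in its class. For a regular elliptic element of order $b$ and of minimal length, the $b$-th power of the positive lift to the braid group is the full twist \cite{BM,HN}.

Let $\dot w$ be a lift of $w$ to the adjoint group. As $w$ fixes no nonzero weight, $\phi_\kappa(w)$ is the trace of $\dot w$ on the whole module. Every lift of a regular elliptic element of order $b$ is conjugate to $\exp(2\pi\sqrt{-1}\,\rho/b)$ \cite{RLYG}.
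\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main} (2)]
For $x\in\rho+Q$ put
\[
f(x)=\lim_{t\to1/b}\ \prod_{\alpha\in\Delta_+}\frac{\sin\pi t(x,\alpha)}{\sin\pi t(\rho,\alpha)}.
\]
This function is antisymmetric under $W$. By Lemma \ref{Lem:regular} and the Weyl character formula, $\phi_\kappa(w)=f(\kappa+\rho)$. So Lemma \ref{Lem:periodic} and Corollary \ref{Cor:trace} give
\begin{equation}\label{eq:num}
D(q)\,\mathcal I\sum_{y\in W}\varepsilon(y)z^{y\rho}=\sum_{x\in\rho+Q}f(x)\,q^{((x,x)-(\rho,\rho))/2b}\,z^x.
\end{equation}

Only the factor $\alpha_*$ of the denominator of $f$ vanishes in the limit. Hence, if $f(x)\neq0$, then $b$ divides $(x,\alpha)$ for at most one positive root $\alpha$. Move such an $x$ into the closed fundamental alcove of $W\ltimes bQ$. Its affine coordinates are integers $n_0,\dots,n_\ell\geq0$ with $\sum a_in_i=b$, where the $a_i$ are the marks of the affine Dynkin diagram. At most one $n_i$ is zero.

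Now $\sum a_i=h$, and $h-b=2,3,4,6$ is the largest mark, which occurs at a single node. This forces $n_i=0$ at that node and $n_i=1$ at all the others. The same argument applies to $\rho$. Therefore $f$ is supported on $W(\rho+bQ)$.

For $x=\rho+b\beta$, each factor $\alpha\neq\alpha_*$ of $f(x)$ equals $(-1)^{(\beta,\alpha)}$. The factor $\alpha_*$ equals $(-1)^{(\beta,\alpha_*)}(1+(\beta,\alpha_*))$. The signs multiply to $(-1)^{2(\beta,\rho)}=1$, so
\[
f(\rho+b\beta)=1+(\beta,\alpha_*).
\]
The stabilizer of $\rho$ in $W\ltimes bQ$ is generated by reflections. Hence the stabilizer of the coset $\rho+bQ$ in $W$ is $\{1,s_{\alpha_*}\}$. It follows that the right sides of \eqref{eq:num} and \eqref{eq:KW} are equal.
\end{proof}

\begin{Rem}
Since $S_\gamma\to0$, we may set $z=1$ in Theorem \ref{Th:main}. For the Deligne exceptional series, $q^{(h+1)/12}\mathcal I$ then becomes the modular or quasimodular form computed in \cite[\S7]{AK}. For example, with $q=e^{2\pi\sqrt{-1}\tau}$ and $'=q\,d/dq$,
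\[
q^{7/12}\,\mathcal I\big|_{z=1}=\frac{E_4'(\tau)}{240\,\eta(\tau)^{10}}\qquad\text{for }\cQ(2,2).
\]
The proof also puts the four non-admissible characters in the form
\[
\ch V_k(\g)=\frac1{D(q)}\sum_{\kappa\in P_+\cap Q}\phi_\kappa(w)\,q^{(\kappa,\kappa+2\rho)/2b}\ch L(\kappa).
\]
With a Coxeter element in place of $w$ and $h$ in place of $b$, the right side is $1$, which is Kostant's formula \cite{Kos}.
\end{Rem}

\begin{Rem}
The members $G_2$ and $F_4$ of the Deligne exceptional series are not treated here. We know of no BPS quiver for them, so the conjecture of \cite{CS} gives no formula to prove in these two cases.
\end{Rem}

\begin{thebibliography}{CSVY}

\bibitem[AK]{AK} T.~Arakawa and K.~Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, in \emph{Lie Groups, Geometry, and Representation Theory}, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem[AM]{AM} T.~Arakawa and A.~Moreau, Joseph ideals and lisse minimal $W$-algebras, \emph{J. Inst. Math. Jussieu} 17 (2018).

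\bibitem[BLL+]{BLL} C.~Beem, M.~Lemos, P.~Liendo, W.~Peelaers, L.~Rastelli and B.~C.~van Rees, Infinite chiral symmetry in four dimensions, \emph{Comm. Math. Phys.} 336 (2015).

\bibitem[BKK]{BKK} R.~Bezrukavnikov, V.~Kac and V.~Krylov, Subregular nilpotent orbits and explicit character formulas for modules over affine Lie algebras, arXiv:2209.08865.

\bibitem[BM]{BM} M.~Brou\'e and J.~Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees, in \emph{Finite Reductive Groups}, Progr. Math. 141, Birkh\"auser, 1997.

\bibitem[BN]{BN} M.~Buican and T.~Nishinaka, On the superconformal index of Argyres--Douglas theories, \emph{J. Phys. A} 49 (2016).

\bibitem[CD1]{CD1} S.~Cecotti and M.~Del Zotto, Infinitely many $N=2$ SCFT with ADE flavor symmetry, arXiv:1210.2886.

\bibitem[CD2]{CD2} S.~Cecotti and M.~Del Zotto, The BPS spectrum of the 4d $N=2$ SCFT's $H_1,H_2,D_4,E_6,E_7,E_8$, arXiv:1304.0614.

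\bibitem[CDG]{CDG} S.~Cecotti, M.~Del Zotto and S.~Giacomelli, More on the $N=2$ superconformal systems of type $D_p(G)$, arXiv:1303.3149.

\bibitem[CNV]{CNV} S.~Cecotti, A.~Neitzke and C.~Vafa, R-twisting and 4d/2d correspondences, arXiv:1006.3435.

\bibitem[CSVY]{CSVY} S.~Cecotti, J.~Song, C.~Vafa and W.~Yan, Superconformal index, BPS monodromy and chiral algebras, arXiv:1511.01516.

\bibitem[CGS]{CGS} C.~C\'ordova, D.~Gaiotto and S.-H.~Shao, Infrared computations of defect Schur indices, arXiv:1606.08429.

\bibitem[CS]{CS} C.~C\'ordova and S.-H.~Shao, Schur indices, BPS particles, and Argyres--Douglas theories, arXiv:1506.00265.

\bibitem[DWZ]{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky, Quivers with potentials and their representations II, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[GRRY]{GRRY} A.~Gadde, L.~Rastelli, S.~Razamat and W.~Yan, The 4d superconformal index from $q$-deformed 2d Yang--Mills, \emph{Phys. Rev. Lett.} 106 (2011).

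\bibitem[GP]{GP} M.~Geck and G.~Pfeiffer, \emph{Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}, Oxford University Press, 2000.

\bibitem[GS]{GS} A.~Goncharov and L.~Shen, Donaldson--Thomas transformations of moduli spaces of $G$-local systems, \emph{Adv. Math.} 327 (2018).

\bibitem[Gre]{Gre} J.~A.~Green, Hall algebras, hereditary algebras and quantum groups, \emph{Invent. Math.} 120 (1995).

\bibitem[HN]{HN} X.~He and S.~Nie, Minimal length elements of finite Coxeter groups, \emph{Duke Math. J.} 161 (2012).

\bibitem[IIO]{IIO} R.~Inoue, T.~Ishibashi and H.~Oya, Cluster realizations of Weyl groups and higher Teichm\"uller theory, \emph{Selecta Math.} 27 (2021).

\bibitem[JM]{JM} C.~Jennings-Shaffer and A.~Milas, Further $q$-series identities and conjectures relating false theta functions and characters, Contemp. Math. 768 (2021).

\bibitem[KW1]{KW1} V.~Kac and M.~Wakimoto, A remark on boundary level admissible representations, \emph{C. R. Math. Acad. Sci. Paris} 355 (2017).

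\bibitem[KW2]{KW2} V.~Kac and M.~Wakimoto, On characters of irreducible highest weight modules of negative integer level over affine Lie algebras, in \emph{Lie Groups, Geometry, and Representation Theory}, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem[KT]{KT} J.~Kamnitzer and P.~Tingley, The crystal commutor and Drinfeld's unitarized $R$-matrix, \emph{J. Algebraic Combin.} 29 (2009).

\bibitem[Kas1]{Kas1} M.~Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, \emph{Duke Math. J.} 63 (1991).

\bibitem[Kas2]{Kas2} M.~Kashiwara, The crystal base and Littelmann's refined Demazure character formula, \emph{Duke Math. J.} 71 (1993).

\bibitem[Kel]{Kel} B.~Keller, On cluster theory and quantum dilogarithm identities, in \emph{Representations of Algebras and Related Topics}, European Mathematical Society, 2011.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, Stability structures, motivic Donaldson--Thomas invariants and cluster transformations, arXiv:0811.2435.

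\bibitem[Kos]{Kos} B.~Kostant, On Macdonald's $\eta$-function formula, the Laplacian and generalized exponents, \emph{Adv. Math.} 20 (1976).

\bibitem[Lus]{Lus} G.~Lusztig, \emph{Introduction to Quantum Groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem[PRV]{PRV} K.~R.~Parthasarathy, R.~Ranga Rao and V.~S.~Varadarajan, Representations of complex semi-simple Lie groups and Lie algebras, \emph{Ann. of Math.} 85 (1967).

\bibitem[RLYG]{RLYG} M.~Reeder, P.~Levy, J.-K.~Yu and B.~Gross, Gradings of positive rank on simple Lie algebras, \emph{Transform. Groups} 17 (2012).

\bibitem[Rin]{Rin} C.~M.~Ringel, Hall algebras and quantum groups, \emph{Invent. Math.} 101 (1990).

\bibitem[SXY]{SXY} J.~Song, D.~Xie and W.~Yan, Vertex operator algebras of Argyres--Douglas theories from M5-branes, arXiv:1706.01607.

\bibitem[Spr]{Spr} T.~A.~Springer, Regular elements of finite reflection groups, \emph{Invent. Math.} 25 (1974).

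\bibitem[VY]{VY} C.~Voigt and R.~Yuncken, Equivariant Fredholm modules for the full quantum flag manifold of $SU_q(3)$, \emph{Doc. Math.} 20 (2015).

\end{thebibliography}

\end{document}
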